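\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[left=2.2cm,right=2.2cm,top=3cm,bottom=3.5cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\alph{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Grad}{\nabla}
\newcommand{\Div}{{\rm div}\,}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\supp}{{\rm supp}\,}
\newcommand{\dx}{\,{\rm d}\vx}
\newcommand{\dt}{\,{\rm d}t}
\newcommand{\ds}{\,{\rm d}s}
\newcommand{\va}{{\bf a}}
\newcommand{\vd}{{\bf d}}
\newcommand{\ve}{{\bf e}}
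\newcommand{\vk}{{\bf k}}
\newcommand{\vm}{{\bf m}}
\newcommand{\vq}{{\bf q}}
\newcommand{\vu}{{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\vw}{{\bf w}}
\newcommand{\vx}{{\bf x}}
\newcommand{\vF}{{\bf F}}
\newcommand{\vxi}{\boldsymbol{\xi}}
\newcommand{\vzeta}{\boldsymbol{\zeta}}
\newcommand{\vphi}{\boldsymbol{\varphi}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\mA}{\mathbb{A}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mM}{\mathbb{M}}
\newcommand{\mN}{\mathbb{N}}
\newcommand{\mS}{\mathbb{S}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\opR}{\mathscr{R}}
\newcommand{\opG}{\mathscr{G}}
\renewcommand{\rho}{\varrho}
\newcommand{\ep}{\varepsilon}
\newcommand{\half}{\tfrac12}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newcommand{\Cweak}{C_{\rm weak}}
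\newcommand{\name}[1]{\textsc{#1}}

\begin{document}

\title{Density of continuous wild data and global existence of weak solutions for the compressible Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Boutros and Markfelder recently proved that the initial data for which the isentropic Euler equations have infinitely many global solutions obeying the local energy inequality are dense in $L^r$, $r<\infty$. Their theorem requires dimension $n\in\{2,3\}$ and an adiabatic exponent $1<\gamma\le 1+2/n$. We prove density for all $n\ge2$ and all $\gamma\ge1$, and in the uniform norm on the space of continuous data. Our solutions are continuous, bounded and bounded away from vacuum on $[0,\infty)\times\T^n$, and they conserve energy locally. For $\gamma\le1+2/n$ we also treat \emph{every} datum of finite energy. It has a global weak solution whose total energy never exceeds the initial one. This solution is unique up to the first time at which a dissipative solution can lose energy, and from that time on there are infinitely many continuous solutions which conserve energy locally. An example shows that the local energy inequality cannot be required before that time. The subsolutions are built by averaging dissipative solutions over Galilean boosts and by restarting them from mollified states.
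\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The barotropic compressible Euler system}

The subject of this paper is the Cauchy problem for
\begin{align}
 \partial_t\rho+\Div\vm&=0,\label{eq:mass}\\
 \partial_t\vm+\Div\mS(U)&=0,\qquad \mS(U):=\frac{\vm\otimes\vm}{\rho}+p(\rho)\id,\label{eq:mom}
\end{align}
on $[0,\infty)\times\T^n$, where $\T^n=\R^n/\Z^n$ and $n\ge2$. We write $U=(\rho,\vm)$ for the pair of density and momentum. The pressure $p\in C([0,\infty))\cap C^\infty((0,\infty))$ satisfies $p(0)=0$ and, for some $\gamma\ge1$,
\begin{equation}\label{eq:pressure}
 p'(\rho)>0,\qquad 0\le\rho\,p''(\rho)\le(\gamma-1)\,p'(\rho)\qquad\text{for all }\rho>0.
\end{equation}
The main example is any positive multiple of $\rho^\gamma$, the isothermal case $\gamma=1$ included. The pressure potential, the energy density and the total energy are
$$
 P(\rho)=\rho\int_1^\rho\frac{p(s)}{s^2}\ds,\qquad e(U)=\frac{|\vm|^2}{2\rho}+P(\rho),\qquad \sE(U)=\int_{\T^n}e(U)\dx .
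$$
At $\rho=0$ we set $P=0$, and we read $|\vm|^2/\rho$ as $0$ if $\vm=0$ and as $\infty$ otherwise. Since $P''=p'/\rho$, assumption \eqref{eq:pressure} implies that
\begin{equation}\label{eq:omega}
 \omega P-\tfrac n2p\ \text{ is convex, where }\ \omega:=\max\big\{1,\tfrac n2(\gamma-1)\big\}.
\end{equation}
Note that $\omega=1$ exactly when $\gamma\le1+\frac2n$.

\begin{rem}\label{rem:compact}
The function $P$ is continuous, strictly convex and superlinear. So $e$ is strictly convex where it is finite, and $\sE$ is weakly lower semicontinuous on $L^1$. The states with given total mass $\mu$ and $\sE\le E$ form a weakly compact subset of $L^1$, on which $\sE\ge P(\mu)$. By \eqref{eq:omega}, $\mS(U)$ is bounded in $L^1$ on this set.
\end{rem}

\subsection{Admissible weak solutions}

A \emph{finite-energy datum} is a pair $U_0\in L^1(\T^n;\R_0^+\times\R^n)$ with $\sE(U_0)<\infty$ and $\mu:=\int\rho_0\dx>0$. It may contain vacuum. The local energy inequality reads
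\begin{equation}\label{eq:energy}
 \partial_te(U)+\Div\Big[\big(e(U)+p(\rho)\big)\frac{\vm}{\rho}\Big]\le0 .
\end{equation}

\begin{defn}\label{defn:sol}
A \emph{weak solution} with datum $U_0$ is a map $U\in\Cweak([0,\infty);L^1(\T^n;\R^+_0\times\R^n))$ with $U(0)=U_0$ and $\sup_t\sE(U(t))<\infty$ which solves \eqref{eq:mass}, \eqref{eq:mom} in the sense of distributions. It is called
\begin{enumerate}
\item \emph{globally admissible} if $\sE(U(t))\le\sE(U_0)$ for all $t\ge0$;
\item \emph{admissible} if $U$ and $1/\rho$ are bounded on $[0,\infty)\times\T^n$ and
$$
 \int_0^\infty\!\!\int_{\T^n}\Big[e(U)\,\partial_t\psi+\big(e(U)+p(\rho)\big)\frac{\vm}{\rho}\cdot\Grad\psi\Big]\dx\dt+\int_{\T^n}e(U_0)\,\psi(0,\cdot)\dx\ge0
$$
for all $0\le\psi\in C_c^\infty([0,\infty)\times\T^n)$;
\item \emph{continuous and conservative on an interval $I$} if $U$ is continuous with $\rho>0$ on $I\times\T^n$, and \eqref{eq:energy} holds with equality in the sense of distributions in the interior of $I\times\T^n$.
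\end{enumerate}
\end{defn}

\subsection{Non-uniqueness, density of wild data and existence}

\name{De~Lellis}-\name{Sz\'ekelyhidi}~\cite{DS10} used convex integration to find data with infinitely many admissible solutions. Such data are called \emph{wild}. Further examples are due to \name{Chiodaroli}~\cite{C14} and \name{Feireisl}~\cite{F14}. Planar Riemann data which produce a shock are wild as well \cite{CDK15,KM18}, and even smooth data can lose uniqueness after a shock has formed \cite{CKMS21}. \name{Giri}-\name{Kwon}~\cite{GK22} obtained non-unique H\"older continuous admissible solutions in three dimensions. They can prescribe a smooth initial density, while the initial momentum comes out of the construction. Higher H\"older exponents, without an energy inequality, were reached by \name{Mao}-\name{Qu}~\cite{MQ26}.

Density of wild data was first shown for incompressible flow, by \name{Sz\'ekelyhidi}-\name{Wiedemann}~\cite{SW12}. For \eqref{eq:mass}, \eqref{eq:mom}, \name{Chen}-\name{Vasseur}-\name{Yu}~\cite{CVY21} proved it in the class of globally admissible solutions. \name{Chiodaroli}-\name{Feireisl}~\cite{CF24} obtained \eqref{eq:energy}, but only on a short time interval which depends on the datum. The strongest result so far is that of \name{Boutros}-\name{Markfelder}~\cite[Thm.~2.2]{BM26}: data with infinitely many bounded solutions satisfying \eqref{eq:energy} on every finite time interval are dense in $L^r$ for $r<\infty$. Both global-in-time results \cite{CVY21,BM26} assume $n\in\{2,3\}$ and $1<\gamma\le1+\frac2n$.

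A density theorem gives no information on an individual datum. For the incompressible equations, \name{Demmel}-\name{Wiedemann}~\cite{DW26} have just proved that every $L^2$ datum has a globally admissible weak solution. They also state that non-uniqueness is equivalent to the existence of a subsolution which loses energy. To our knowledge the corresponding existence problem for compressible flow has remained open.

In this paper we remove the restrictions on $\gamma$ and $n$ from \cite{BM26} and pass from $L^r$ to the uniform norm. In the range $\gamma\le1+\frac2n$ we also solve the existence problem and describe exactly when uniqueness is lost.

\subsection{Outline of this paper}

The results are stated in Sect.~\ref{sec:result}. Sect.~\ref{sec:ci} develops a convex integration scheme which turns smooth subsolutions into continuous solutions. Sect.~\ref{sec:bb} provides the tools for building subsolutions, and Sect.~\ref{sec:proof} proves the theorems. Sect.~\ref{sec:remarks} contains a comparison with \cite{BM26}, a counterexample, and the questions we leave open. Some standard material is collected in the appendix. No earlier convex integration theorem is used.

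\section{Statement of the main results}\label{sec:result}

\begin{defn}\label{defn:wild}
A datum is \emph{wild} if it has infinitely many admissible weak solutions on $[0,\infty)$, no two of which agree on any interval $(0,T)$.
\end{defn}

\begin{thm}\label{thm:density}
Let $n\ge2$, and let $p$ satisfy \eqref{eq:pressure} for some $\gamma\ge1$. For every $U_0\in C(\T^n;\R_0^+\times\R^n)$ and $\ep>0$ there is a wild datum $U_{0,\ep}\in C(\T^n;\R^+\times\R^n)$ with
$$
 \|U_{0,\ep}-U_0\|_{L^\infty(\T^n)}<\ep .
$$
More precisely, $U_{0,\ep}$ has infinitely many admissible weak solutions which are continuous and conservative on $[0,\infty)$. They share one smooth density, and any two of them differ at every time $t>0$. In particular, wild data are dense in $L^r(\T^n;\R_0^+\times\R^n)$ for all $r\in[1,\infty)$.
\end{thm}

The second theorem needs no perturbation of the datum.

\begin{thm}\label{thm:all}
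Let $n\ge2$, and let $p$ satisfy \eqref{eq:pressure} with $1\le\gamma\le1+\frac2n$. For every finite-energy datum $U_0$ there is a time $T_*\in[0,\infty]$ such that the following assertions hold.
\begin{enumerate}
\item There is a globally admissible weak solution with $\sE(U(t))=\sE(U_0)$ for all $t\ne T_*$.
\item All globally admissible weak solutions coincide for $t\le T_*$, and they have energy $\sE(U_0)$ for $t<T_*$.
\item If $T_*<\infty$, then infinitely many solutions as in (a) are continuous and conservative on $(T_*,\infty)$. Any two of these differ at every time $t>T_*$. They are bounded and bounded away from vacuum on $[T_1,\infty)\times\T^n$ for each $T_1>T_*$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:char}
With dissipative solutions as in Defn.~\ref{defn:diss} below, the time is
\begin{equation}\label{eq:Tstar}
 T_*=\inf\big\{t\ge0\ \big|\ \sE(U(t))<\sE(U_0)\text{ for some dissipative solution with datum }U_0\big\}.
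\end{equation}
Thus uniqueness fails immediately if and only if dissipative solutions can lose energy at arbitrarily small times. Moreover, a globally admissible weak solution which loses energy, for instance in a shock, is never the only one.
\end{rem}

For larger $\gamma$ we can still start from any datum, at the price of an arbitrarily small jump of the energy at $t=0$.

\begin{thm}\label{thm:jump}
Let $n\ge2$, and let $p$ satisfy \eqref{eq:pressure} for some $\gamma\ge1$. For every finite-energy datum $U_0$ and every $E>\sE(U_0)$ there are infinitely many weak solutions which are continuous and conservative on $(0,\infty)$ and satisfy $\sE(U(t))=E$ for all $t>0$.
\end{thm}

\section{Convex integration}\label{sec:ci}

We follow the pattern of steps and stages of \name{Nash}~\cite{N54}, which was brought to the Euler equations in \cite{DS13}. The energy flux is treated as an unknown, as in \cite{I22,DK22,GK22} for H\"older solutions and in \cite{GeK22,M24,BM26} for bounded ones. The scheme below allows an arbitrarily large flux, works for all $n\ge2$, and controls the perturbation pointwise.

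\subsection{Preliminaries}

Put $G:=P-\frac n2p$ and consider the system
\begin{align}
 \partial_t\rho+\Div\vm&=0,\qquad \partial_t\vm+\Div\mM=0,\label{eq:lin}\\
 \partial_t\eta+\Div\vF&=0,\qquad\text{where }\eta:=\half\tr\mM+G(\rho),\label{eq:lin-energy}
\end{align}
with a symmetric matrix $\mM$. In this section $I$ is any interval and $\rho$ is a fixed smooth positive function on $I\times\T^n$. So the unknown is $z=(\vm,\mM,\vF)$. We describe $z$ by the equivalent variables $(\vu,\mC,\vq)$ defined through
\begin{equation}\label{eq:variables}
\begin{gathered}
 \vm=\rho\vu,\qquad \mM=\rho(\vu\otimes\vu+\mC)+p(\rho)\id,\\
 \vF=\rho\Big[\big(\half|\vu|^2+\half\tr\mC+P'(\rho)\big)\vu+\mC\vu+\vq\Big].
\end{gathered}
\end{equation}
One may think of $\mC$ and $\vq$ as the averages of $\vw\otimes\vw$ and $\half|\vw|^2\vw$ over an unresolved velocity fluctuation $\vw$. We have $\eta=e(U)+\half\rho\,\tr\mC$ and $\rho P'=P+p$. Hence, if $\mC=0$ and $\vq=0$, the system becomes \eqref{eq:mass}, \eqref{eq:mom} together with equality in \eqref{eq:energy}.

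\begin{defn}
A \emph{subsolution} on $I$ is a smooth solution of \eqref{eq:lin}, \eqref{eq:lin-energy} on $I\times\T^n$ with $\mC$ positive definite. Its \emph{total energy} is the constant $\int\eta\dx$. We attach to it the positive functions
$$
 \kappa:=\frac{1}{2\,\tr(\mC^{-1})},\qquad \Theta:=\frac{(\tr\mC)^{3/2}+|\vq|}{\kappa}.
$$
\end{defn}

Note that $\mC\ge2\kappa\id$ and $\kappa^{1/2}\le(\tr\mC)^{1/2}\le\Theta$.

The letter $c$ denotes constants which depend only on $n$. A \emph{tolerance} is a continuous function $I\to(0,1)$. We use the right inverses $\opR$ and $\opG$ of the divergence from Lemma~\ref{lemma:antidiv}. The values of $\opR$ are symmetric and trace-free.

Let $z,\wt z$ be smooth solutions of \eqref{eq:lin}, \eqref{eq:lin-energy}. We call $\wt z$ a \emph{modification} of $z$ if $\wt\vm-\vm$ and $\tr(\wt\mM-\mM)$ have zero spatial mean at every time. In this case the total energies agree, and we put
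$$
 [\wt z-z](t):=\|\opR(\wt\vm-\vm)(t)\|_{C^0}+\|\opG\,\tr(\wt\mM-\mM)(t)\|_{C^0}.
$$

\subsection{Adding oscillations}

Oscillating profiles depend on a variable $y\in\T^1$, and $\mean{\cdot}$ is the mean in $y$. Given a unit vector $\vxi$ and $s\in\R$, we write $H^\lambda(t,\vx):=H\big(t,\vx,\lambda(\vxi\cdot\vx-st)\big)$.

\begin{lemma}\label{lemma:wave}
Let $B\subset I\times\T^n$ be compact and of spatial diameter less than $\frac14$, so that $\vxi\cdot\vx$ can be defined near $B$. Let $Z=(Z_\vm,Z_\mM,Z_\vF)$ be a smooth function of $(t,\vx,y)$ which vanishes for $(t,\vx)\notin B$ and satisfies $\mean Z=0$ and
\begin{equation}\label{eq:cone}
 Z_\vm\cdot\vxi=0,\qquad Z_\mM\vxi=sZ_\vm,\qquad Z_\vF\cdot\vxi=\tfrac s2\,\tr Z_\mM .
\end{equation}
Then every smooth solution $z$ of \eqref{eq:lin}, \eqref{eq:lin-energy} has modifications $z+w_\lambda$ such that $w_\lambda-Z^\lambda\to0$ and $[w_\lambda]\to0$ uniformly as $\lambda\to\infty$. Moreover, $w_\lambda$ vanishes at all times outside the time projection of $B$.
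\end{lemma}

\begin{proof}
Let $Y$ be the primitive of $Z_\vm$ in $y$ with $\mean Y=0$. Since $Y\cdot\vxi=0$, the field
$$
 w_\vm:=\lambda^{-1}\Div\big(Y^\lambda\otimes\vxi-\vxi\otimes Y^\lambda\big)
$$
equals $Z_\vm^\lambda+\lambda^{-1}H^\lambda$ with a smooth $H$ such that $\mean H=0$. It is divergence-free and has zero spatial mean. Consider
$$
 r_1:=\partial_tw_\vm+\Div Z_\mM^\lambda,\qquad r_2:=\half\partial_t\tr Z_\mM^\lambda+\Div Z_\vF^\lambda .
$$
The terms of order $\lambda$ cancel by \eqref{eq:cone}. So $r_i=H_i^\lambda+O(\lambda^{-1})$ with $\mean{H_i}=0$. Hence $r_1$, $r_2$ and $Z^\lambda$ are bounded, and they tend to zero in $\mathcal D'(\T^n)$ uniformly in $t$. Also $\int r_1\dx=0$. Set
$$
 w_\mM:=Z_\mM^\lambda-\opR r_1-\frac1n\Big(\int\tr Z_\mM^\lambda\dx\Big)\id,\qquad w_\vF:=Z_\vF^\lambda-\opG r_2 .
$$
Then $\partial_tw_\vm+\Div w_\mM=0$, $\half\partial_t\tr w_\mM+\Div w_\vF=0$ and $\int\tr w_\mM\dx=0$. The convergence follows from Lemma~\ref{lemma:antidiv}.
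\end{proof}

The next lemma removes a prescribed part of $\mC$ and $\vq$ in one direction.

\begin{lemma}\label{lemma:step}
Let $z$ be a smooth solution of \eqref{eq:lin}, \eqref{eq:lin-energy}, let $\va\perp\vxi$ be unit vectors, and let $\ep$ be a tolerance. Let $A,\varsigma\in C^\infty(I\times\T^n)$ and $W:=|A|(1+|\varsigma|)$. Then there is a modification $\wt z$ with $[\wt z-z]\le\ep$ and, pointwise,
\begin{gather*}
 |\wt\vu-\vu|\le cW+\ep,\qquad |\wt\mC-\mC+A^2\,\va\otimes\va|\le\ep,\\
 |\wt\vq-\vq+A^3\varsigma\,\va|\le cW\,|\vxi\cdot\mC\va|+\ep .
\end{gather*}
It agrees with $z$ at all times outside the time projection of $\supp A$.
\end{lemma}

\begin{proof}
Let $\delta$ be a tolerance, which we fix at the end. Lemma~\ref{lemma:partition} gives a locally finite family $(\chi_i)_{i\ge1}$ with $\sum\chi_i^2=1$, such that each point lies in at most $n+2$ of the compact supports $B_i$. We take the $B_i$ so small that Lemma~\ref{lemma:wave} applies and that $|\vu\cdot\vxi-s_i|\le\delta$ on $B_i$ for some constants $s_i$. Note that $\sum\chi_i^3\ge(n+2)^{-1/2}$. With $g$ from Lemma~\ref{lemma:profile} put
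$$
 f_i(t,\vx,y):=\chi_i\,A\;g\Big(\frac{2\varsigma}{\sum_j\chi_j^3},\,y\Big),\qquad \|f_i\|:=\sup_y|f_i| .
$$
Then
\begin{equation}\label{eq:moments}
 \mean{f_i}=0,\qquad\sum_i\mean{f_i^2}=A^2,\qquad\half\sum_i\mean{f_i^3}=A^3\varsigma,\qquad\sum_i\|f_i\|\le cW .
\end{equation}

We add one wave after the other, starting from $z_0=z$. In this paragraph $(\vu,\mC,\vq)$ are the variables of $z_{i-1}$, and $f=f_i$. Let $\wh z(t,\vx,y)$ be given by
\begin{equation}\label{eq:target}
 \wh\vu=\vu+f\va,\qquad\wh\mC=\mC-\mean{f^2}\,\va\otimes\va,\qquad\wh\vq=\vq-\half\mean{f^3}\,\va-(\vxi\cdot\mC\va)f\,\vxi .
\end{equation}
Write $b:=\half|\vu|^2+\half\tr\mC+P'(\rho)$ and $k:=f\,\vu\cdot\va+\half(f^2-\mean{f^2})$. By \eqref{eq:variables}, $Z:=\wh z-z_{i-1}$ has the components
\begin{align*}
 Z_\vm&=\rho f\va,\\
 Z_\mM&=\rho\big[f(\va\otimes\vu+\vu\otimes\va)+(f^2-\mean{f^2})\,\va\otimes\va\big],\\
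 Z_\vF&=\rho\Big[k\vu+f\big(\mC\va-(\vxi\cdot\mC\va)\vxi\big)+\big((b+k)f-\mean{f^2}(\vu\cdot\va+f)-\half\mean{f^3}\big)\va\Big].
\end{align*}
Here $\half\tr Z_\mM=\rho k$. Since $\mean k=0$ and $\mean{kf}=\mean{f^2}\vu\cdot\va+\half\mean{f^3}$, we have $\mean Z=0$. Moreover, \eqref{eq:cone} holds with $\vu\cdot\vxi$ in place of $s$. Therefore Lemma~\ref{lemma:wave}, with $s=s_i$ and $B=B_i\cap\supp A$, applies to
$$
 Z-(\vu\cdot\vxi-s_i)\,\rho\,\big(0,\ f(\va\otimes\vxi+\vxi\otimes\va),\ k\vxi\big).
$$
We set $z_i:=z_{i-1}+w_\lambda$. For large $\lambda$ we obtain $[z_i-z_{i-1}]+|\vu_i-\wh\vu^\lambda|\le2^{-i}\delta$ and
\begin{equation}\label{eq:step-error}
 |\mC_i-\wh\mC^\lambda|+|\vq_i-\wh\vq^\lambda|\le2^{-i}\delta+c\,\|f_i\|\,\big(1+|\vu_{i-1}|+\|f_i\|\big)\,|\vu_{i-1}\cdot\vxi-s_i| .
\end{equation}

From now on $(\vu,\mC,\vq)$ refer to $z$ again. By \eqref{eq:moments} we have $|\vu_i-\vu|\le cW+\delta$ for all $i$. Because $\va\perp\vxi$, we also have $|(\vu_i-\vu)\cdot\vxi|\le\delta$, and hence $|\vu_{i-1}\cdot\vxi-s_i|\le2\delta$ on $B_i$. So the sum of the errors \eqref{eq:step-error} over all $i$ is at most $K\delta$, where $K:=c(1+W)(1+|\vu|+W)$. In particular $|\vxi\cdot(\mC_i-\mC)\va|\le K\delta$.

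On each compact time interval the sequence $(z_i)$ is eventually constant. Let $\wt z$ be its limit. Summing \eqref{eq:target} and using \eqref{eq:moments}, we obtain all claims with $c(1+W)K\delta$ in place of $\ep$. This is at most $\ep$ for a suitable $\delta$.
\end{proof}

\begin{lemma}\label{lemma:stage}
Let $z$ be a subsolution, let $\delta$ be smooth with $0<\delta\le\half\kappa$, and let $\ep$ be a tolerance. Then there is a modification $\wt z$ with
$$
 |\wt\vu-\vu|\le c\,\Theta,\qquad|\wt\mC-\delta\id|+|\wt\vq|+[\wt z-z]\le\ep .
$$
\end{lemma}

\begin{proof}
Let $\ep_1\le\min\{\kappa^{1/2},\kappa^{3/2}\}$ be a tolerance. By Lemma~\ref{lemma:nash} we have $\mC-\kappa\id=\sum_{l\ge1}A_l^2\,\va_l\otimes\va_l$ with smooth $A_l$. At most $c$ terms are non-zero at any point, and only finitely many are non-zero on a compact time interval. Clearly $A_l^2\le\tr\mC$. Apply Lemma~\ref{lemma:step} successively with $(\va_l,A_l)$, any $\vxi\perp\va_l$, $\varsigma=0$ and tolerance $2^{-l}\ep_1$. All intermediate matrices have norm at most $2\,\tr\mC$. So the resulting modification $z^1$ satisfies
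$$
 |\vu^1-\vu|\le c(\tr\mC)^{1/2},\qquad|\mC^1-\kappa\id|\le\ep_1,\qquad|\vq^1|\le|\vq|+c(\tr\mC)^{3/2}\le c\,\kappa\Theta .
$$

Now apply Lemma~\ref{lemma:step} for $j=1,\dots,n$ with tolerance $\ep_1$ and
$$
 \va=\ve_j,\qquad A=(\kappa-\delta)^{1/2},\qquad\varsigma=A^{-3}\,\vq^1\cdot\ve_j ,
$$
taking for $\vxi$ another coordinate vector. Since $\half\kappa\le A^2\le\kappa$, we have $W\le c\,\Theta$. Throughout these $n$ steps the off-diagonal entries of the current matrix are at most $(n+1)\ep_1$. Hence the result satisfies $|\wt\vu-\vu|\le c\,\Theta$ and
$$
 |\wt\mC-\delta\id|+|\wt\vq|+[\wt z-z]\le c(1+\Theta)\ep_1 .
$$
It remains to take $\ep_1$ small.
\end{proof}

\subsection{Existence of infinitely many continuous solutions}

\begin{prop}\label{prop:ci}
Let $z$ be a subsolution on $I$ with total energy $E$, and let $\ep$ be a tolerance. There are infinitely many $\wt\vm=\rho\wt\vu\in C(I\times\T^n;\R^n)$, any two of which differ at every $t\in I$, such that:
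\begin{enumerate}
\item $(\rho,\wt\vm)$ solves \eqref{eq:mass}, \eqref{eq:mom} and satisfies \eqref{eq:energy} with equality in the sense of distributions, and $\sE(\rho,\wt\vm)=E$ at all times;
\item $|\wt\vu-\vu|\le c\,\Theta$ pointwise;
\item $\wt\vm-\vm$ has zero spatial mean and $\|\opR(\wt\vm-\vm)(t)\|_{C^0}\le\ep(t)$ for all $t\in I$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $z_0=z$ and $\delta_k:=(8n)^{-k}\kappa$. We use Lemma~\ref{lemma:stage} to find successive modifications $z_k$, $k\ge1$, with
\begin{equation}\label{eq:iteration}
 |\mC_k-\delta_k\id|\le\half\delta_k,\qquad|\vq_k|\le\delta_k^{3/2},\qquad[z_k-z_{k-1}]\le2^{-k}\ep .
\end{equation}
The induction continues because \eqref{eq:iteration} gives $\kappa_k\ge\delta_k/(4n)=2\delta_{k+1}$. It also gives $\Theta_k\le c\,\delta_k^{1/2}$. Hence
\begin{equation}\label{eq:increments}
 |\vu_1-\vu|\le c\,\Theta,\qquad|\vu_{k+1}-\vu_k|\le c\,\delta_k^{1/2}\quad\text{for }k\ge1 .
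\end{equation}
So $(\vu_k,\mC_k,\vq_k)$ converges locally uniformly to a limit $(\wt\vu,0,0)$, and (a)--(c) follow.

At every time we have $\sE(\rho,\wt\vm)=E>\sE(\rho,\vm)$. Thus the continuous function $\|\opR(\wt\vm-\vm)(t)\|_{C^0}$ is positive on $I$. Given finitely many solutions, we repeat the construction with a tolerance below all these functions. By (c), the new solution differs from each earlier one at every time.
\end{proof}

\subsection{Modification of the subsolution and the initial datum}

The solutions of Prop.~\ref{prop:ci} have a common continuous initial value if $\Theta$ vanishes at $t=0$. The next proposition arranges this. Data are adjusted in a similar way in \cite{DS10,SW12,BM26}.

\begin{prop}\label{prop:data}
Let $z$ be a subsolution on $[0,\infty)$. Then there are a subsolution $z^*$ on $(0,\infty)$, with the same density and with $z^*=z$ for $t\ge1$, and a field $\vu_*\in C(\T^n;\R^n)$ such that
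$$
 |\vu_*-\vu(0,\cdot)|\le c\,\Theta(0,\cdot),\qquad\lim_{t\to0}\big(\|\vu^*(t)-\vu_*\|_{C^0}+\|\Theta^*(t)\|_{C^0}\big)=0 .
$$
\end{prop}

\begin{proof}
On $I=[0,1]$ construct $z_k$ as in \eqref{eq:iteration}, \eqref{eq:increments}, and require in addition that $[z_{k+1}-z_k]\le\ep_k$ for small constants $\ep_k$. Let $\vu_*:=\lim_k\vu_k(0,\cdot)$.

For $k\ge0$ let $\chi_k(t)\in[0,1]$ be smooth, equal to $1$ near $2^{-k-1}$ and to $0$ near $2^{-k}$. For $2^{-k-1}\le t\le2^{-k}$ set
$$
 z^*:=(1-\chi_k)z_k+\chi_kz_{k+1}-\dot\chi_k\Big(0,\ \opR(\vm_{k+1}-\vm_k),\ \half\opG\,\tr(\mM_{k+1}-\mM_k)\Big),
$$
and set $z^*:=z$ for $t\ge1$. This is a smooth solution of \eqref{eq:lin}, \eqref{eq:lin-energy}.

Ignore the last term for a moment. Put $\alpha_0=1-\chi_k$, $\alpha_1=\chi_k$ and $\vd_i=\vu_{k+i}-\vu^*$. By \eqref{eq:variables}, the convex combination has $\vu^*=\alpha_0\vu_k+\alpha_1\vu_{k+1}$, and its other two variables are
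$$
 \sum_{i=0,1}\alpha_i\big(\mC_{k+i}+\vd_i\otimes\vd_i\big),\qquad\sum_{i=0,1}\alpha_i\Big(\vq_{k+i}+\mC_{k+i}\vd_i+\half\big(\tr\mC_{k+i}+|\vd_i|^2\big)\vd_i\Big).
$$
The matrix is at least $\half\delta_{k+1}\id$. For $k\ge1$ we have $|\vd_i|\le c\,\delta_k^{1/2}$, so the matrix is at most $c\,\delta_k\id$ and the vector has length at most $c\,\delta_k^{3/2}$.

The ignored term changes the matrix and the vector by at most $K\|\dot\chi_k\|_{C^0}\ep_k$. Here $K$ does not depend on $k$ or on the $\ep_k$, by \eqref{eq:increments}. For small $\ep_k$ we conclude that $\mC^*>0$, and that $\Theta^*\le c\,\delta_k^{1/2}$ on the $k$-th interval for $k\ge1$. The claims follow, since $(\vu_k)$ converges uniformly on $[0,1]\times\T^n$.
\end{proof}

\section{Building blocks for the subsolution}\label{sec:bb}

\subsection{Dissipative solutions}

The following notion is essentially that of \cite{BFH20,FLMS}, written in terms of the total stress.

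\begin{defn}\label{defn:diss}
Let $E$ be a bounded measurable function of time. Let $U\in\Cweak([0,\infty);L^1)$ have $\rho\ge0$ and bounded energy. Let $\mM$ be a bounded, weakly-$*$ measurable function of $t$ whose values are symmetric matrix-valued measures on $\T^n$. The pair $(U,\mM)$ is a \emph{dissipative solution with bound $E$} if \eqref{eq:lin} holds in the sense of distributions and, for a.e.~$t$,
\begin{equation}\label{eq:diss}
 \fD:=\mM-\mS(U)\ge0,\qquad\sE(U)+\frac1{2\omega}\int_{\T^n}\tr\fD\le E(t).
\end{equation}
It is a \emph{dissipative solution with datum $U_0$} if $U(0)=U_0$ and the bound is the constant $\sE(U_0)$.
\end{defn}

\begin{prop}\label{prop:ex}
Every finite-energy datum has a dissipative solution.
\end{prop}

For the $\gamma$-law and $n\le3$ this is known \cite{BFH20,FLMS}. Appendix~\ref{sec:app-ex} gives a proof in our generality. We record four simple facts.
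\begin{itemize}
\item If $E$ is constant, then $\sE(U(t))\le E$ for every $t$, by lower semicontinuity.
\item We may stop a dissipative solution at any time $\tau$ and continue it by a dissipative solution with datum $U(\tau)$. The bound after time $\tau$ is then $\sE(U(\tau))$.
\item Condition \eqref{eq:diss} is equivalent to
\begin{equation}\label{eq:convex}
 \vxi\cdot\mS(U)\vxi\le\vxi\cdot\mM\vxi\ \ \text{for all }\vxi,\qquad\int_{\T^n}H(U)\dx+\frac1{2\omega}\int_{\T^n}\tr\mM\le E,
\end{equation}
where $H(U):=(1-\frac1\omega)\frac{|\vm|^2}{2\rho}+P(\rho)-\frac n{2\omega}p(\rho)$. Both $\vxi\cdot\mS(U)\vxi$ and $H(U)$ are convex in $U$, by \eqref{eq:pressure} and \eqref{eq:omega}. By Jensen's inequality, \eqref{eq:diss} is therefore preserved when $(U,\mM,E)$ is averaged.
\item A subsolution with stress $\mM$ has total energy $\sK:=\sE(U)+\half\int\tr\fD$. For a dissipative solution, \eqref{eq:diss} only gives
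\begin{equation}\label{eq:cost}
 \sK\le E+(\omega-1)\big(E-\sE(U)\big).
\end{equation}
\end{itemize}

We need two notions of regularity.

\begin{defn}
A \emph{pre-subsolution} on $(T_0,\infty)$ is a distributional solution $(U,\mM)$ of \eqref{eq:lin} with $\mM\ge\mS(U)$ a.e., such that $U$, $\mM$ and $1/\rho$ belong to $L^\infty((T_1,\infty);C^k(\T^n))$ for all $T_1>T_0$ and all $k$.

A \emph{Gaussian state} is a function $V\in C^\infty(\T^n;\R^+\times\R^n)$ whose Fourier coefficients are $O(\exp(-\beta|\vk|^2))$ for some $\beta>0$.
\end{defn}

By \eqref{eq:lin}, the part $U$ of a pre-subsolution is Lipschitz from $[T_1,\infty)$ to $C^k(\T^n)$.

\subsection{Averaging over Galilean boosts}

Let $\Gamma_\sigma$ be the periodic Gaussian kernel with Fourier coefficients $\exp(-2\pi^2\sigma^2|\vk|^2)$, and write $f_\sigma:=f*\Gamma_\sigma$.

\begin{lemma}\label{lemma:boost}
Let $(U,\mM)$ be a dissipative solution with bound $E$ and total mass $\mu>0$. Let $\sigma\in W^{2,\infty}_{\rm loc}([T_0,\infty))$ be convex, non-decreasing and positive for $t>T_0$. Put $a:=\sigma\dot\sigma$, and assume that $\dot a=\dot\sigma^2+\sigma\ddot\sigma$ is bounded. Then
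\begin{align*}
 \ov\rho&:=\rho_\sigma,\qquad\ov\vm:=\vm_\sigma-a\Grad\rho_\sigma,\\
 \ov\mM&:=\mM_\sigma-a\big(\Grad\vm_\sigma+\Grad\vm_\sigma^\top\big)+a^2\Grad^2\rho_\sigma+\dot a\,\rho_\sigma\id
\end{align*}
is a pre-subsolution on $(T_0,\infty)$, and it satisfies \eqref{eq:diss} with the bound $E+\frac{n\mu}2\dot a$. Each $\ov U(t)$ is a Gaussian state. If $\sigma(T_0)=0$, then $\ov U(t)\rightharpoonup U(T_0)$ in $L^1$ as $t\to T_0$.
\end{lemma}

\begin{proof}
We have $\partial_t(f_\sigma)=(\partial_tf)_\sigma+a\Delta f_\sigma$. Hence $\partial_t\ov\rho=-\Div\ov\vm$ and
$$
 \partial_t\ov\vm=-\Div\mM_\sigma+a\Delta\vm_\sigma-\dot a\Grad\rho_\sigma+a\Grad\Div\vm_\sigma-a^2\Grad\Delta\rho_\sigma=-\Div\ov\mM .
$$

Fix a time at which \eqref{eq:diss} holds. For $\vzeta\in\R^n$ let $(U^{\vzeta},\mM^{\vzeta})$ be the translate by $\sigma\vzeta$ of
$$
 \big(\rho,\ \ \vm+\dot\sigma\rho\vzeta,\ \ \mM+\dot\sigma(\vm\otimes\vzeta+\vzeta\otimes\vm)+\dot\sigma^2\rho\,\vzeta\otimes\vzeta\big).
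$$
Its defect is a translate of $\fD$, and its energy is $\sE(U)+\dot\sigma\vzeta\cdot\int\vm\dx+\frac\mu2\dot\sigma^2|\vzeta|^2$. We average over $\vzeta$ with respect to the standard normal distribution. Integration by parts shows that the averages of $f(\vx-\sigma\vzeta)$ against $1$, $\vzeta$ and $\vzeta\otimes\vzeta$ are $f_\sigma$, $-\sigma\Grad f_\sigma$ and $f_\sigma\id+\sigma^2\Grad^2f_\sigma$. So the average of $(U^{\vzeta},\mM^{\vzeta})$ is $(\ov U,\ov\mM-\sigma\ddot\sigma\rho_\sigma\id)$. By \eqref{eq:convex} it satisfies \eqref{eq:diss} with the bound $E+\frac{n\mu}2\dot\sigma^2$. The remaining term $\sigma\ddot\sigma\rho_\sigma\id$ is non-negative because $\sigma$ is convex. It raises the bound by at most $\frac{n\mu}2\sigma\ddot\sigma$.

For $\sigma\ge\sigma_1>0$ the kernels $\Gamma_\sigma$, $\sigma\Grad\Gamma_\sigma$ and $\sigma^2\Grad^2\Gamma_\sigma$ are bounded in every $C^k$, and $\Gamma_\sigma$ has a positive lower bound. This gives the required regularity. The decay of the Fourier coefficients is clear. If $\sigma(T_0)=0$, then $\ov U(t)\to U(T_0)$ in the sense of distributions, and Rem.~\ref{rem:compact} upgrades this to weak convergence in $L^1$.
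\end{proof}

\subsection{Restarting from mollified states}

The next proposition removes the restriction on $\gamma$.

\begin{prop}\label{prop:restart}
Let $V$ be a Gaussian state and $\delta>0$. Then there is a pre-subsolution on $(0,\infty)$ with $\sK\le\sE(V)+\delta$ a.e., whose bounds are uniform down to $t=0$, and with $U(0)=V$.
\end{prop}

\begin{proof}
Put $\delta':=\delta/(2\omega)$ and $V_0:=V$. Suppose that $V_j$ is a Gaussian state with the same mass $\mu$ as $V$ and with $\sE(V_j)=\sE(V)-j\delta'$.

For small $s>0$ we can write $V_j=W*\Gamma_s$ with a smooth $W$, and $W\to V_j$ uniformly as $s\to0$. Fix $s$ so that $W$ has positive density and $\sE(W)\le\sE(V_j)+\delta'$. Take a dissipative solution with datum $W$ and apply Lemma~\ref{lemma:boost} with $\sigma\equiv s$. We obtain a pre-subsolution $(\ov U,\ov\mM)$ with $\ov U(0)=V_j$ and bound $\sE(V_j)+\delta'$. Since $\sigma$ is constant, its $C^k$ bounds are uniform on $[0,\infty)$.

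The function $t\mapsto\sE(\ov U(t))$ is continuous. Let $t_j\in(0,\infty]$ be the first time at which it equals $\sE(V_j)-\delta'$. On $(0,t_j)$, estimate \eqref{eq:cost} gives
$$
 \sK\le\sE(V_j)+\delta'+2(\omega-1)\delta'\le\sE(V)+\delta .
$$
If $t_j=\infty$, we stop. Otherwise we continue with the Gaussian state $V_{j+1}:=\ov U(t_j)$.

As $\sE(V_j)\ge P(\mu)$, the process stops after finitely many rounds. The pieces match at their end points, so their concatenation is the desired pre-subsolution.
\end{proof}

\subsection{Regularisation in time and definition of $\vF$}

\begin{prop}\label{prop:smooth}
Let $(U,\mM)$ be a pre-subsolution on $(T_0,\infty)$ and $E\in\R$. Assume that $\operatorname{ess\,sup}_{t\ge T_1}\sK(t)<E$ for every $T_1>T_0$. Then there is a subsolution $(\wt\rho,\wt z)$ on $(T_0,\infty)$ with total energy $E$ and the same mass, such that $\|\wt U(t)-U(t)\|_{C^0}\to0$ as $t\to T_0$. The functions $\wt\rho$, $1/\wt\rho$, $\wt\vu$ and $\wt\Theta$ are bounded on $[T_0+1,\infty)\times\T^n$.
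\end{prop}

\begin{proof}
We may take $T_0=0$. The function $\ell(t):=E-\operatorname{ess\,sup}_{s\ge t/2}\sK(s)$ is positive and non-decreasing. Let $\mA(t):=\int_1^t(t-s)\mM(s)\ds$, so that $\partial_t^2\mA=\mM$. By \eqref{eq:lin}, $\vm+\Div\partial_t\mA$ is constant in time and $\rho-\Div\Div\mA$ is affine in time.

Choose a smooth partition of unity $(\chi_j)_{j\ge0}$ on $(0,\infty)$ with $\supp\chi_0\subset[\half,\infty)$ and $\supp\chi_j\subset[2^{-j-1},2^{-j+1}]$ for $j\ge1$. Let $\psi_j$ be an even, non-negative mollifier in time of radius $h_j<2^{-j-2}$. Put $\wt\mA:=\sum_j\chi_j\,(\mA*\psi_j)$ and
$$
 \wt\rho:=\rho+\Div\Div(\wt\mA-\mA),\qquad\wt\vm:=\vm-\Div\partial_t(\wt\mA-\mA),\qquad\mN:=\partial_t^2\wt\mA .
$$
These functions are smooth and solve \eqref{eq:lin} with stress $\mN$.

On $\supp\chi_j$, the differences $\mA*\psi_j-\mA$ and $\partial_t(\mA*\psi_j-\mA)$ are $O(h_j)$ in $C^2(\T^n)$. Since $\sum\chi_j=1$, it follows that
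$$
 \wt U=U+O(h),\qquad\mN=\sum_j\chi_j\,(\mM*\psi_j)+O(h).
$$
Here $O(h)$ is bounded by the sum of $K_jh_j$ over those $j$ with $t\in\supp\chi_j$, and the constants $K_j$ do not depend on the radii. On $[2^{-j-2},\infty)$ the function $U$ is Lipschitz in time, bounded, and bounded away from vacuum. Consequently
$$
 \mN\ge\mS(\wt U)-O(h)\id,\qquad\wt\sK:=\int\big(\half\tr\mN+G(\wt\rho)\big)\dx\le E-\ell+O(h).
$$
We choose the radii so that $\wt\rho\ge\half\rho$ and all terms $O(h)$ are at most $\min\{t,\ell(t)/(4n)\}$. Now set
$$
 \wt\mM:=\mN+\tfrac2n(E-\wt\sK)\id,\qquad\wt\vF:=-\opG\,\partial_t\wt\eta .
$$
Then $\wt\mM-\mS(\wt U)\ge\frac\ell n\id$ and $\int\wt\eta\dx=E$, so \eqref{eq:lin-energy} holds.

For $t\ge1$ we have $(\wt U,\mN)=(U,\mM)*\psi_0$, which is bounded together with all its derivatives, and $\ell(t)\ge\ell(1)$. This gives the last claim.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

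\subsection{Outline of the proofs and comparison with the literature}

The overall plan is that of \name{Boutros}-\name{Markfelder}~\cite{BM26}. One mollifies a dissipative solution, adds a spatially constant multiple of $\id$ to the stress, finds the flux from a Poisson equation, and applies convex integration. Three obstacles have to be overcome to go beyond their result.

\begin{itemize}[leftmargin=2.9cm]
\item[\textbf{Difficulty 1:}] If $\omega>1$, replacing a pressure defect by velocity oscillations costs more energy than the defect contains, see \eqref{eq:cost}. So the defect must be kept small at all times. Restarting a dissipative solution in order to discard its defect is an idea from \cite{BFH20,FJL25}. On its own it does not help here, because mollification creates a new defect. In Prop.~\ref{prop:restart} we instead restart from the \emph{mollified} state and choose a new mollification scale each time.

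\item[\textbf{Difficulty 2:}] If the datum is fixed, there is no spare energy at the initial time. \name{Demmel}-\name{Wiedemann}~\cite{DW26} gain some by mixing a subsolution with a restarted one. They then mollify at a time-dependent scale and absorb the error into the stress. We use both ideas. For a compressible fluid the continuity equation has to be preserved too, and no error can be moved into the pressure. Lemma~\ref{lemma:boost} achieves this with a Gaussian kernel of convex width.

\item[\textbf{Difficulty 3:}] Closeness in the uniform norm requires $\Theta$ to be small at $t=0$, whereas our flux is not under control. We correct the subsolution in a thin initial layer, see Sect.~\ref{sec:layer}.
\end{itemize}

\subsection{Density of wild data}

We prove Thm.~\ref{thm:density}. By uniform approximation we may assume that $U_0$ is a trigonometric polynomial with $\rho_0>0$, and hence a Gaussian state. Let $\delta\in(0,1)$.

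\subsubsection{Step 1: A global subsolution}

Apply Prop.~\ref{prop:restart} to $U_0$, and then Prop.~\ref{prop:smooth} with $E:=\sE(U_0)+2\delta$. This gives a subsolution on $(0,\infty)$ with total energy $E$ whose state tends to $U_0$ uniformly as $t\to0$. After a small shift in time we have a subsolution $(\rho,z)$ on $[0,\infty)$ with
$$
 \|U(0)-U_0\|_{C^0}<\delta,\qquad0<\lambda:=\frac{2\big(E-\sE(U(0))\big)}{n\mu}<\frac{6\delta}{n\mu}.
$$
The functions $\rho$, $1/\rho$, $\vu$ and $\Theta$ are bounded.

\subsubsection{Step 2: The initial layer}\label{sec:layer}

Let $(\vm(0),\mN_0,\vF_0)$ be the triple which corresponds to $(\vu(0),\lambda\id,0)$ under \eqref{eq:variables}, with density $\rho(0)$. Our choice of $\lambda$ means that $\int\tr(\mN_0-\mM(0))\dx=0$. Put
$$
 \mN(t):=\mN_0-\frac{2t}n\Big(\partial_tG(\rho)\big|_{t=0}+\Div\vF_0\Big)\id .
$$
Let $\chi$ be smooth with values in $[0,1]$, equal to $1$ near $0$ and to $0$ on $[1,\infty)$. For small $\tau>0$ write $\chi_\tau(t)=\chi(t/\tau)$ and define
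\begin{align*}
 \mM^\tau&:=\mM+\chi_\tau(\mN-\mM)+\nu^\tau(t)\id,\\
 \vm^\tau(t)&:=\vm(t)+\int_t^\infty\Div(\mM^\tau-\mM)\ds,\qquad\rho^\tau(t):=\rho(t)+\int_t^\infty\Div(\vm^\tau-\vm)\ds .
\end{align*}
The function $\nu^\tau$ does not affect $U^\tau$. We choose it so that $\int\eta^\tau\dx=E$ at all times. Finally, set
$$
 \vF^\tau:=\vF^\sharp-\opG\big(\partial_t\eta^\tau+\Div\vF^\sharp\big),\qquad\text{where }\vF^\sharp:=\vF+\chi_\tau(\vF_0-\vF).
$$
Then $(\rho^\tau,z^\tau)$ is a smooth solution of \eqref{eq:lin}, \eqref{eq:lin-energy} which equals $(\rho,z)$ for $t\ge\tau$.

On $[0,\tau]$, both $U^\tau-U$ and $\partial_t(\rho^\tau-\rho)$ are $O(\tau)$ in every $C^k(\T^n)$. Also $\nu^\tau=O(\tau)$, because $\int\tr(\mN-\mM)\dx=O(t)$. Up to $O(\tau)$, the matrix $\mM^\tau-\mS(U^\tau)$ is thus a convex combination of the positive definite matrices $\mM(0)-\mS(U(0))$ and $\lambda\rho(0)\id$. So we have a subsolution when $\tau$ is small.

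At $t=0$ the definition of $\mN$ yields
$$
 \partial_t\eta^\tau+\Div\vF_0=\tfrac n2\dot\nu^\tau+\partial_t\big(G(\rho^\tau)-G(\rho)\big).
$$
The operator $\opG$ annihilates the first term on the right, and the second term is $O(\tau)$. Hence $\mC^\tau(0)\to\lambda\id$ and $\vq^\tau(0)\to0$ uniformly as $\tau\to0$. We fix $\tau$ so small that
\begin{equation}\label{eq:layer}
 \|U^\tau(0)-U_0\|_{C^0}<\delta,\qquad\Theta^\tau(0,\cdot)\le c\,\lambda^{1/2}.
\end{equation}

\subsubsection{Step 3: The wild datum and its solutions}

Apply Prop.~\ref{prop:data} to $z^\tau$ and define $U_{0,\ep}:=(\rho^\tau(0),\rho^\tau(0)\vu_*)$. By \eqref{eq:layer},
$$
 \|U_{0,\ep}-U_0\|_{C^0}\le\delta+c\,\big(\|\rho_0\|_{C^0}+1\big)(\delta/\mu)^{1/2},
$$
which is less than $\ep$ if $\delta$ is small.

Prop.~\ref{prop:ci}, applied to $z^*$ on $(0,\infty)$, gives infinitely many solutions with $|\wt\vu-\vu^*|\le c\,\Theta^*$. They are bounded because $\vu^*$ and $\Theta^*$ are. Since $\Theta^*\to0$ and $\vu^*\to\vu_*$ uniformly as $t\to0$, they extend continuously to $t=0$ with value $U_{0,\ep}$. By continuity, the local energy equality extends to test functions which do not vanish at $t=0$. So the solutions are admissible. The statement on $L^r$ follows because continuous data are dense in $L^r$. \qed

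\subsection{Existence and non-uniqueness for a given datum}

We prove Thm.~\ref{thm:all}. Now $\omega=1$. Put $E_0:=\sE(U_0)$ and define $T_*$ by \eqref{eq:Tstar}.

\subsubsection{Step 1: The solution before $T_*$}

Every dissipative solution with datum $U_0$ has $\sE(U(t))=E_0$ for $t<T_*$. By \eqref{eq:diss} its defect vanishes for a.e.~$t<T_*$, so it solves \eqref{eq:mass}, \eqref{eq:mom} on that interval. The midpoint of two dissipative solutions is again one, and hence also has energy $E_0$ for $t<T_*$. By strict convexity of $e$, the two solutions agree for $t<T_*$, and by weak continuity also at $T_*$.

A globally admissible weak solution is a dissipative solution with $\mM=\mS(U)$. This proves (b). If $T_*=\infty$, Prop.~\ref{prop:ex} gives (a). From now on let $T_*<\infty$.

\subsubsection{Step 2: An energy gap at all later times}

There are times $t_k\ge T_*$ with $t_k\to T_*$, and dissipative solutions $U^k$ with datum $U_0$, such that $E_k:=\sE(U^k(t_k))<E_0$. We restart $U^k$ at time $t_k$, so that its bound is $E_k$ for $t>t_k$. The average $(U,\mM):=\sum_{k\ge1}2^{-k}(U^k,\mM^k)$ is then a dissipative solution with bound $E_0-L$, where
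$$
 L(t):=\sum_{k:\,t_k<t}2^{-k}(E_0-E_k).
$$
The function $L$ is bounded and non-decreasing, and it is positive for $t>T_*$.

\subsubsection{Step 3: The subsolution}

Define $\sigma$ by $\sigma(T_*)=\dot\sigma(T_*)=0$ and
$$
 \ddot\sigma=\Big(\frac{L}{2n\mu}\Big)^{1/2}\ \text{ on }(T_*,T_*+1),\qquad\ddot\sigma=0\ \text{ on }(T_*+1,\infty).
$$
Since $L$ is non-decreasing, both $\dot\sigma^2$ and $\sigma\ddot\sigma$ are at most $L/(2n\mu)$. Lemma~\ref{lemma:boost} therefore gives a pre-subsolution on $(T_*,\infty)$ with bound $E_0-\half L$. As $\omega=1$, this means $\sK\le E_0-\half L$. By Prop.~\ref{prop:smooth} we obtain a subsolution on $(T_*,\infty)$ with total energy $E_0$. Its state tends to $U(T_*)$ in the sense of distributions as $t\to T_*$.

\subsubsection{Step 4: Infinitely many solutions}\label{sec:final}

Apply Prop.~\ref{prop:ci} with a tolerance which tends to zero as $t\to T_*$. We obtain infinitely many solutions which are continuous and conservative on $(T_*,\infty)$ and have energy $E_0$. They differ pairwise at every time. By Props.~\ref{prop:ci}~(b) and \ref{prop:smooth} they are bounded and bounded away from vacuum on each $[T_1,\infty)\times\T^n$, $T_1>T_*$.

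By Prop.~\ref{prop:ci}~(c) and Rem.~\ref{rem:compact}, they converge weakly in $L^1$ to $U(T_*)$ as $t\to T_*$. We extend them by $U$ on $[0,T_*]$. The extensions are weakly continuous and their stresses are bounded in $L^1$, so they solve \eqref{eq:mass}, \eqref{eq:mom} across $t=T_*$. Finally, $\sE(U(T_*))\le E_0$. This proves (a) and (c). \qed

\subsection{Arbitrary data for large $\gamma$}

\begin{proof}[Proof of Thm.~\ref{thm:jump}]
Put $E_0:=\sE(U_0)$ and $\delta:=(E-E_0)/(4\omega)$. Apply Lemma~\ref{lemma:boost} to a dissipative solution with datum $U_0$, with $\sigma(t)=(2\delta/(n\mu))^{1/2}\,t$. The result $(\ov U,\ov\mM)$ has the bound $E_0+\delta$, and $\ov U(t)\rightharpoonup U_0$ as $t\to0$.

By lower semicontinuity there is $t_1>0$ such that $\sE(\ov U)\ge E_0-\delta$ on $(0,t_1]$. On this interval \eqref{eq:cost} gives $\sK\le E_0+2\omega\delta$. We continue from the Gaussian state $\ov U(t_1)$, whose energy is at most $E_0+\delta$, by means of Prop.~\ref{prop:restart}. The result is a pre-subsolution on $(0,\infty)$ with $\sK\le E_0+2\omega\delta<E$. Now apply Props.~\ref{prop:smooth} and \ref{prop:ci} as in Sect.~\ref{sec:final}.
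\end{proof}

\section{Comparison with \cite{BM26} and further remarks}\label{sec:remarks}

A datum which is wild in the sense of Defn.~\ref{defn:wild} is wild in the sense of \cite{BM26}, so Thm.~\ref{thm:density} contains \cite[Thm.~2.2]{BM26}. It adds all exponents and dimensions, the uniform norm, continuity of the solutions, and equality in \eqref{eq:energy}. It also provides one family of solutions which is bounded on the whole half-line.

One would like the solutions of Thm.~\ref{thm:all} to satisfy \eqref{eq:energy} for all $t>0$. As noted in \cite{DW26}, this needs more integrability than the energy provides. The following example shows that the stronger statement is false.

\begin{prop}\label{prop:shear}
Let $n\ge2$ and assume \eqref{eq:pressure}. There is $f\in L^2(\T^1)$, not in $L^3$ on any interval, such that the only dissipative solution with datum $U_0=(1,f(x_2)\ve_1)$ is $U\equiv U_0$. Hence $T_*=\infty$, and the energy flux of the only globally admissible weak solution is nowhere locally integrable.
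\end{prop}

\begin{proof}
Let $(J_i)_{i\ge1}$ list the open subintervals of $(0,1)$ with rational end points. Choose $0\le b_i\in C_c^\infty(J_i)$ inductively such that
$$
 \|b_i\|_{L^3}\ge i,\qquad\|b_i\|_{L^2}\le2^{-i}\exp(-iL_{i-1}),\qquad\text{where }L_j:=1+\sum_{i\le j}\|b_i'\|_{C^0}.
$$
Let $f:=\sum_ib_i$ and $f_j:=\sum_{i\le j}b_i$. Then $f$ is not in $L^3$ on any interval, and $\|f-f_j\|_{L^2}\le\exp(-jL_j)$.

Let $(U,\mM)$ be a dissipative solution with datum $U_0$. Put $\vv_j:=f_j(x_2)\ve_1$ and
$$
 \mathcal H_j(t):=\sE(U_0)-P(1)-\int\vm\cdot\vv_j\dx+\half\int\rho|\vv_j|^2\dx .
$$
This function is Lipschitz, and $\mathcal H_j(0)=\half\|f-f_j\|_{L^2}^2$. By \eqref{eq:diss}, for a.e.~$t$,
$$
 \mathcal H_j\ge\int\frac{|\vm-\rho\vv_j|^2}{2\rho}\dx+\int\big(P(\rho)-P(1)\big)\dx+\frac1{2\omega}\int\tr\fD ,
$$
and all three terms are non-negative. From \eqref{eq:lin} we get
$$
 \dot{\mathcal H}_j=-\int f_j'\,\frac{(m_1-\rho f_j)\,m_2}{\rho}\dx-\int f_j'\,\fD_{12}\le\omega L_j\mathcal H_j .
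$$
So $\mathcal H_j(t)\le\exp\big((\omega t-2j)L_j\big)\to0$ as $j\to\infty$. Hence $\rho=1$ and $\vm=f(x_2)\ve_1$. This stationary shear flow is indeed a weak solution.
\end{proof}

Several questions are not settled by our results.
\begin{itemize}
\item For $\gamma>1+\frac2n$ we do not know whether every datum has a globally admissible solution, that is, whether the energy jump in Thm.~\ref{thm:jump} can be removed.
\item For bounded or smooth data, we do not prove \eqref{eq:energy} on the part of $(0,T_*)$ where the solution is not classical. The solutions of Thm.~\ref{thm:all}~(c) may also be unbounded as $t\downarrow T_*$. So Thm.~\ref{thm:all} does not contain the results \cite{CDK15,KM18,CKMS21} on bounded solutions.
\item Thm.~\ref{thm:density} does not give uniform approximation of discontinuous bounded data, and it gives no H\"older exponent.
\end{itemize}

\appendix

\section{Existence of dissipative solutions}\label{sec:app-ex}

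\begin{proof}[Proof of Prop.~\ref{prop:ex}]
Let $X_N$ be the space of $\R^n$-valued trigonometric polynomials of degree at most $N$. The state $U_0^N:=U_0*\Gamma_{1/N}$ is smooth, has positive density, and satisfies $\sE(U_0^N)\le\sE(U_0)$. We look for $\rho>0$ and $\vu(t)\in X_N$ with
\begin{equation}\label{eq:galerkin}
 \partial_t\rho+\Div(\rho\vu)=0,\qquad\frac{\rm d}{{\rm d}t}\int\rho\vu\cdot\vphi\dx=\int\mS(\rho,\rho\vu):\Grad\vphi\dx\quad\text{for all }\vphi\in X_N .
\end{equation}
Initially $\rho=\rho_0^N$, and $\vu$ is the orthogonal projection of $\vm_0^N/\rho_0^N$ onto $X_N$ in $L^2(\rho_0^N\dx)$. This projection does not increase the energy.

Let $\Phi$ be the flow of $\vu$, so that $\rho\circ\Phi=\rho_0^N/\det\Grad\Phi$. Let $\pi\in X_N^*$ be the functional $\vphi\mapsto\int\rho\vu\cdot\vphi\dx$. The pair $(\Phi,\pi)$ determines $\vu$, since $\int\rho|\vphi|^2\dx$ is positive definite on $X_N$. After the change of variables $\vx\mapsto\Phi(\vx)$ in the integrals, \eqref{eq:galerkin} is a locally Lipschitz ordinary differential equation for $(\Phi,\pi)\in C^1\times X_N^*$. So it has a local solution. Testing with $\vphi=\vu$ shows that $\sE(\rho,\rho\vu)$ is constant.

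Thus $\rho(t)$ stays in a weakly compact set of densities of mass $\mu$. A non-zero trigonometric polynomial vanishes only on a null set. By compactness, $\int\rho|\vphi|^2\dx$ is therefore \emph{uniformly} positive definite on $X_N$. It follows that $\vu(t)$ is bounded in $X_N$, and the solution $U^N=(\rho,\rho\vu)$ is global.

By Rem.~\ref{rem:compact}, the $U^N(t)$ lie in a fixed weakly compact subset of $L^1$, and $\mS(U^N)$ is bounded in $L^\infty_tL^1_\vx$. By \eqref{eq:galerkin}, each Fourier coefficient of $U^N$ is Lipschitz in time, uniformly for large $N$. Along a subsequence, $U^N\to U$ in $\Cweak([0,T];L^1)$ for all $T$, and $\mS(U^N)\to\mM$ weakly-$*$. The limit solves \eqref{eq:lin} and has $U(0)=U_0$. The pairs $(U^N,\mS(U^N))$ satisfy \eqref{eq:convex} with $E=\sE(U_0)$. We integrate these inequalities against non-negative test functions and use the weak lower semicontinuity of convex integrals. This gives \eqref{eq:convex} for $(U,\mM)$ at a.e.~time.
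\end{proof}

\section{Auxiliary lemmas}

\begin{lemma}\label{lemma:antidiv}
There are linear operators $\opR$, from vector fields to symmetric trace-free matrix fields, and $\opG$, from functions to vector fields, which preserve smoothness, vanish on constants, and satisfy
$$
 \Div\opR\vv=\vv-\int\vv\dx,\qquad\Div\opG f=f-\int f\dx .
$$
If a sequence is bounded in $L^\infty(\T^n)$ and tends to zero in the sense of distributions, then its images under these operators tend to zero uniformly.
\end{lemma}

\begin{proof}
Take $\opG=\Grad\Delta^{-1}$ and, as in \cite{DS13} for $n=3$, build $\opR$ from an elliptic problem. We set $\opR\vv=\Grad\vw+\Grad\vw^\top-\frac2n(\Div\vw)\id$, where $\vw$ is the mean-free solution of $\Delta\vw+(1-\frac2n)\Grad\Div\vw=\vv-\int\vv\dx$. Both operators are bounded from $L^r$ to $W^{1,r}$ for $1<r<\infty$. For $r>n$ the latter space embeds compactly into $C^0$.
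\end{proof}

\begin{lemma}\label{lemma:partition}
Let $X$ be a smooth $d$-dimensional manifold, possibly with boundary. For every open cover of $X$ there is a countable family of smooth functions $\chi_i\ge0$ with $\sum\chi_i^2=1$ and the following properties. The supports are compact and locally finite, each lies in a member of the cover, and each point belongs to at most $d+1$ of them.
\end{lemma}

\begin{proof}
We may assume that the members of the cover are relatively compact. Since $X$ has covering dimension $d$, the cover has a locally finite open refinement in which each point lies in at most $d+1$ sets. Take a partition of unity $(\phi_i)$ subordinate to this refinement, and put $\chi_i=\phi_i(\sum_j\phi_j^2)^{-1/2}$.
\end{proof}

\begin{lemma}[\name{Nash}~\cite{N54}]\label{lemma:nash}
There are unit vectors $\va_l$ and smooth functions $A_l$ on the cone of positive definite matrices such that $\mC=\sum_lA_l(\mC)^2\,\va_l\otimes\va_l$. The supports of the $A_l$ are locally finite, and at most $c(n)$ terms are non-zero at any $\mC$.
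\end{lemma}

\begin{proof}
Take a basis of the symmetric matrices which consists of matrices $\va\otimes\va$. Its sum is positive definite, and after a linear change of variables in $\R^n$ the sum equals any given $\mC_0>0$. The coordinates with respect to the transformed basis are then positive near $\mC_0$, so they have smooth square roots. Patch these local decompositions together with Lemma~\ref{lemma:partition}.
\end{proof}

\begin{lemma}\label{lemma:profile}
There is $g\in C^\infty(\R\times\T^1)$ such that, for every $\varsigma\in\R$, the function $g(\varsigma,\cdot)$ satisfies $\mean g=0$, $\mean{g^2}=1$, $\mean{g^3}=\varsigma$ and $|g|\le c(1+|\varsigma|)$.
\end{lemma}

\begin{proof}
Choose $h\in C_c^\infty((0,\half))$ with $\int h=0$, $\int h^2=\half$ and $b:=\int h^3>0$. Put
$$
 \alpha_\pm:=1+\Big(1+\frac{\varsigma^2}{4b^2}\Big)^{1/2}\pm\frac{\varsigma}{2b},\qquad g(\varsigma,y):=\alpha_+h\big(\alpha_+^2y\big)-\alpha_-h\big(\alpha_-^2(y-\half)\big)
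$$
for $y\in[0,1]$. Since $\alpha_\pm\ge1$, the two terms are supported in $(0,\half)$ and $(\half,1)$. Each has mean zero and second moment $\half$, and $\mean{g^3}=b(\alpha_+-\alpha_-)=\varsigma$.
\end{proof}

\end{document}
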